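\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand*{\CC}{\mathbb C}
\newcommand*{\RR}{\mathbb R}
\newcommand*{\XX}{\mathbb X}
\newcommand*{\A}{\mathfrak A}
\newcommand*{\nN}{\mathscr N}
\newcommand*{\cZ}{\mathcal Z}
\renewcommand*{\H}{\mathscr H}
\newcommand*{\Hb}{H_{\mathrm{cb}}}
\newcommand*{\Lw}{L^\infty_{w*}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\begin{document}
\title[Cohomology and stability for convolution algebras]{Hochschild cohomology and stability for convolution algebras of connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a connected semisimple Lie group $G$ with finite centre, we show that $L^1(G)$ is stable under small perturbations of its product if and only if $\H^2(L^1(G),L^1(G))=0$, and that this happens exactly when $G$ has no factor of real rank one or of Hermitian type. We also extend Losert's derivation theorem to all degrees below twice the smallest rank of a factor. Finally, $L^1(G)$ and the convolution algebra of nuclear operators are simplicially trivial for every second countable almost connected group.
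\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a locally compact group, and let $\nN^p(G)$, $1<p<\infty$, be Neufang's convolution algebra of nuclear operators on $L^p(G)$ \cite{Neuf}. Pirkovskii \cite{Pirk} proved that $\nN^p(G)$, like $L^1(G)$, is biflat only when $G$ is amenable. For other groups, the cohomology of these algebras has to be found one bimodule at a time.

The two basic bimodules are the algebra itself and its dual. In degree one the answers hold for every $G$. Johnson \cite{J91} proved that $\H^1(L^1(G),L^\infty(G))=0$, and Losert \cite{Los} solved the derivation problem by proving that $\H^1(L^1(G),M(G))=0$; see also \cite{BGM}. In higher degrees the answer depends on $G$, as the free group already shows \cite{J72}. These degrees govern perturbations of the product: a Banach algebra $A$ with $\H^2(A,A)=\H^3(A,A)=0$ is {\em stable} \cite{J77,RT}. This applies to $L^1(G)$ for amenable $G$. As far as we know, stability of $L^1(G)$ has not been proved for any nonamenable connected group.

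Our main result (Theorem \ref{thm:main}) settles the stability problem for semisimple Lie groups. The algebra $L^1(G)$ is stable if and only if $G$ has no simple factor of real rank one or of Hermitian type. For instance, $L^1(SL_n(\RR))$ and $L^1(SL_n(\CC))$ are stable exactly when $n\ge3$.

The positive half comes from a higher-degree form of Losert's theorem (Theorem \ref{thm:meas}), which covers all connected groups and the simple groups over local fields. For the negative half we deform the convolution of a rank one group by the holonomy of an $L^1$-valued connection on its symmetric space.

For the dual bimodule there is no such dichotomy. We show (Theorem \ref{thm:simp}) that $\H^n(A,A^*)=0$ for all $n\ge1$ if $A$ is $L^1(G)$ or $\nN^p(G)$ and $G$ is almost connected.

The closest earlier result is Monod's vanishing theorem below twice the rank \cite{M10}, and we take from it the use of Tits buildings. That theorem needs semi-separable coefficients and does not apply to $M(G)$, where the Mautner phenomenon fails: $\delta_a$ is fixed by $a$. We get past this with an $L$-projection, the tool used in degree one in \cite{BGM}. For ordinary cohomology with $L^1$ coefficients, vanishing below the rank was proved in \cite{BBBS}. Amenability of centralizers, which underlies Section 3, was used for discrete groups by Choi \cite{Choi}.

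\begin{remark}
Stability refers to isomorphisms close to the identity. We do not decide whether our rank one deformations are abstractly isomorphic to $L^1(G)$. Nor do we claim that the range of degrees in Theorem \ref{thm:meas} is optimal in higher rank.
\end{remark}

\section{Preliminaries}
All groups and locally compact spaces below are second countable. For a Banach algebra $A$ and a Banach $A$-bimodule $E$, we write $(C^n(A,E),\delta)$ for the complex of bounded Hochschild cochains and $\H^n(A,E)$ for its cohomology. The product of $A$ is denoted by $m_0\in C^2(A,A)$.

We call $A$ {\em stable} if, for each $\eta>0$, every associative $m\in C^2(A,A)$ sufficiently close to $m_0$ admits an algebra isomorphism $T\colon(A,m)\to(A,m_0)$ with $\|T-1\|<\eta$.

A {\em $G$-space} is a standard measure space with a nonsingular action of $G$. Amenability of $G$-spaces is understood in the sense of Zimmer \cite[\S4.3]{Zim}. The space $G/N$ is amenable if $N$ is an amenable closed subgroup, and a $G$-space with an amenable factor is amenable. A {\em coefficient module} is the dual of a separable Banach space with a continuous isometric $G$-action. Its continuous bounded cohomology $\Hb^n(G,E)$ is the cohomology of the complex $C_b(G^{n+1},E)^G$. We use the following facts from \cite[\S\S5.7, 7, 8]{M01} and \cite{BM2}. Here $Y$ is an amenable $G$-space.
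\begin{itemize}
\item[(a)] The complex $\Lw(Y^{n+1},E)^G$ and its alternating subcomplex compute $\Hb^n(G,E)$ isometrically. A bounded equivariant chain map between any of these resolutions, extending an operator on $E$, induces the map in cohomology determined by that operator.
\item[(b)] $\Hb^n(G,\Lw(Y,E))=0$ for $n\ge1$.
\item[(c)] If a closed amenable normal subgroup $R$ acts trivially on $E$, then inflation $\Hb^n(G/R,E)\to\Hb^n(G,E)$ is bijective.
\end{itemize}

Let $E$ be $M(G)$ or $L^\infty(G)$. Each $T\in C^n(L^1(G),E)$ has the form
\begin{equation}\label{kernel}
T(f_1,\dots,f_n)=\int f_1(s_1)\cdots f_n(s_n)\,F(s_1,\dots,s_n)\cdot\delta_{s_1\cdots s_n}\,ds
\end{equation}
for a unique $F\in\Lw(G^n,E)$ of the same norm. This turns $\delta$ into the inhomogeneous group coboundary for the conjugation action (cf. \cite{J72}). By (a) with $Y=G$,
\begin{equation}\label{ident}
\H^n(L^1(G),E)\cong\Hb^n(G,E).
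\end{equation}
The invariant part of $M(G)$ is its centre $ZM(G)$.

\begin{lemma}\label{lemma:LM}
The map $\H^n(L^1(G),L^1(G))\to\H^n(L^1(G),M(G))$ is bijective for $n\ge2$.
\end{lemma}
\begin{proof}
The algebra $L^1(G)$ acts by zero on $W=M(G)/L^1(G)$. Identify $W$ with the space of singular measures, which is complemented in $M(G)$. Let $(e_\nu)$ be a b.a.i., and let $T$ be a $W$-valued $n$-cocycle. If $n=1$, then $T=0$. If $n\ge2$, let $S$ be the singular part of a pointwise weak$^*$ cluster point of $T(e_\nu,\cdot\,,\dots,\cdot)$. The identity $\delta T(e_\nu,\dots)=0$ gives $T=-\delta S$. Now use the long exact sequence.
\end{proof}

By a {\em simple factor} we mean a group $S=\mathbf S(k)/\text{centre}$, where $k$ is a local field and $\mathbf S$ is a connected, simply connected, almost $k$-simple group of $k$-rank at least one. For $k=\RR$ these are the connected noncompact simple Lie groups with trivial centre. We say that $G$ is {\em of semisimple type} if it has a closed amenable normal subgroup $R$ such that
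\[
G/R=S_1\times\dots\times S_l
\]
is a product of simple factors. Let $r(G)$ be the smallest rank of the $S_i$, with $r(G)=\infty$ if $l=0$. Every connected group is of semisimple type, by the Gleason--Yamabe theorem and the Levi decomposition.

We recall some structure theory \cite[Ch.~I]{Mar}. Fix a maximal split torus of $\mathbf S$ and a set $\Delta$ of simple roots. For $I\subset\Delta$ choose a cocharacter $\lambda_I$ that is zero on $I$ and positive on $\Delta\setminus I$. Put $a_I=\lambda_I(t)$, where $|t|>1$. The parabolic subgroup $P_I$ consists of those $g$ for which $a_I^{-n}ga_I^n$ converges. The limit is a retraction onto the centralizer $L_I$ of $a_I$, with nilpotent kernel $U_I$. Replacing $a_I$ by its inverse gives $P_I^-$ and $U_I^-$.

The group $S$ is abstractly simple, and it is generated by $U_I$ and $U_I^-$ if $I\ne\Delta$. This gives (d) below. For (e), see \cite{BM1,BM2}.
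\begin{itemize}
\item[(d)] (Mautner's lemma.) In a continuous isometric representation of $S$, a vector fixed by some $a_I$ with $I\ne\Delta$ is fixed by $S$.
\item[(e)] For $G$ of semisimple type, $\Hb^2(G,\CC)=0$ if and only if no $S_i$ is a Lie group of Hermitian type.
\end{itemize}

\section{Simplicial cohomology}
\begin{lemma}\label{lemma:conj}
If $G$ is almost connected, then its action by conjugation on $G$, equipped with Haar measure, is amenable.
\end{lemma}
\begin{proof}
The quotient $S$ of $G$ by its amenable radical is an open subgroup of $\Aut(\mathfrak s)$ for a semisimple real Lie algebra $\mathfrak s$. It suffices to treat the factor $S$. Since $\Aut(\mathfrak s)$ is a real algebraic group, the conjugacy classes of $S$ are locally closed and its centralizers have finitely many components \cite[Ch.~3]{Zim}. An action with locally closed orbits is amenable if almost all stabilizers are amenable \cite[\S5.3]{ADR}. So we need only show that the fixed subalgebra of almost every $x\in S$ is solvable.

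This subalgebra lies in the generalized $1$-eigenspace $\mathfrak h$ of $x$, which is also a subalgebra. On each component of $S$, the dimension of $\mathfrak h$ is minimal outside a proper analytic subset. Take $x$ with minimal dimension. For small $h\in\mathfrak h$ the automorphism $xe^{\ad h}$ preserves $\mathfrak h$ and has no eigenvalue $1$ on $\mathfrak s/\mathfrak h$. By minimality it is unipotent on $\mathfrak h$.

Let $\mathfrak l$ be the quotient of $\mathfrak h$ by its radical. We have found a nonempty open set of unipotent elements in $\Aut(\mathfrak l)$. Unipotent automorphisms lie in the identity component, so by analyticity this whole component is unipotent. Hence $\mathfrak l=0$.
\end{proof}

\begin{lemma}\label{lemma:ext}
Let $0\to I\to\A\to A\to0$ be an extension of Banach algebras whose dual sequence splits as a sequence of Banach spaces. Suppose that $\A I=0$ and that $\A$ has a right b.a.i. $(e_\nu)$. If $n\ge1$ and $\H^n(A,A^*)=0$, then $\H^n(\A,\A^*)=0$.
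\end{lemma}
\begin{proof}
All limits are weak$^*$ limits along a cofinal ultrafilter. The right action on $I^*$ is zero. Hence an $I^*$-valued $n$-cocycle $T$ is, up to sign, the coboundary of $\lim T(\cdot\,,\dots,\cdot\,,e_\nu)$. It therefore suffices to prove that $\H^n(\A,A^*)=0$.

Let $\mathcal F_j$ consist of the $A^*$-valued cochains that vanish whenever one of their last $j$ arguments lies in $I$. Since $\A I=0$, this is a subcomplex. Take an $n$-cocycle $T\in\mathcal F_{j-1}$, where $1\le j\le n$, and put $k=n-j+1$. Let $a_1,\dots,a_n\in\A$ with $a_k\in I$.

If $k=1$, the identity $\delta T(e_\nu,a_1,\dots,a_n)=0$ reads $e_\nu\cdot T(a_1,\dots,a_n)=0$, so $T\in\mathcal F_j$. If $k\ge2$, define $S\in\mathcal F_{j-1}$ by
\[
S(b_1,\dots,b_{n-1})=\lim T(b_1,\dots,b_{k-2},e_\nu,b_{k-1},\dots,b_{n-1}).
\]
In $\delta T(a_1,\dots,a_{k-1},e_\nu,a_k,\dots,a_n)$ all terms after the one containing $a_{k-1}e_\nu$ vanish. In the limit we get
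\[
(\delta S+(-1)^{k-1}T)(a_1,\dots,a_n)=0.
\]
So $T$ is cohomologous to an element of $\mathcal F_j$. By induction every $n$-cocycle is cohomologous to one in $\mathcal F_n$. Such a cocycle descends to $A$, where it is a coboundary.
\end{proof}

\begin{theorem}\label{thm:simp}
Let $G$ be almost connected, and let $A$ be $L^1(G)$ or $\nN^p(G)$, $1<p<\infty$. Then $\H^n(A,A^*)=0$ for all $n\ge1$.
\end{theorem}
\begin{proof}
For $L^1(G)$, combine \eqref{ident}, Lemma \ref{lemma:conj} and (b). The canonical homomorphism $\nN^p(G)\to L^1(G)$ satisfies the hypotheses of Lemma \ref{lemma:ext}, by \cite[\S\S2 and 4]{Pirk}.
\end{proof}

\section{Cohomology with coefficients in measures}
In this section $G$ acts continuously on a locally compact space $X$, and $E=M(X)$. A {\em continuous band} is a $G$-invariant subspace $V=L^1(X,\nu)\subset E$, with $\nu$ a finite measure, on which $G$ acts continuously. It is separable. Taking absolutely continuous parts gives a contractive equivariant projection $P\colon E\to V$.

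\begin{lemma}\label{lemma:band}
\begin{itemize}
\item[(i)] The values of any $f\in C_b(G^{n+1},E)^G$ lie in a continuous band.
\item[(ii)] $P$ takes weak$^*$ measurable functions to strongly measurable functions.
\item[(iii)] For each closed normal subgroup $N$, there is a bounded $G$-equivariant projection $Q_N\colon V\to V^N$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The closed span $W$ of the values is separable and invariant, and $G$ acts continuously on it. The closed span of $C_0(X)W$ is the required band.

(ii) For $\mu\in E$ and $v\in V$ we have
\[
\|P\mu-v\|=\|\mu-v\|-\inf_{w\in V}\|\mu-w\|.
\]
The infimum can be taken over a countable set, and the norm is a supremum over countably many functions in $C_0(X)$. So the left side is a weak$^*$ measurable function of $\mu$. Since $V$ is separable, this suffices.

(iii) The space $V^N$ is a separable sublattice, so it contains a positive element $h$ of maximal support $X_0$. The set $X_0$ is $G$-invariant modulo null sets. Conditional expectation with respect to $h$ gives, for $v\in V$, a unique $Q_Nv\in V^N$ that agrees with $v$ on the essentially $N$-invariant subsets of $X_0$. Uniqueness gives equivariance.
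\end{proof}

Fix a continuous band $V$ and a $G$-equivariantly complemented subspace $K\subset V$. For a $G$-space $Y$, consider the complex of strongly measurable functions
\[
D^q(Y)=L^\infty(G^{q+1}\times Y,K)^G\qquad(q\ge0),
\]
with the homogeneous coboundary in the group variables. Its cohomology in degree zero is $L^\infty(Y,K)^G$. By Lemma \ref{lemma:band}(ii), it is a direct summand of $\Lw(G^{q+1}\times Y,E)^G$. By (a) and (b), it therefore has no cohomology in positive degrees when $Y$ is amenable. Normalizing the first group variable gives isomorphisms
\begin{equation}\label{param}
D^q(Y)\cong L^\infty(G^q\times Y,K),
\end{equation}
natural in $Y$.

We call a complex {\em acyclic} if its cohomology vanishes in every degree, including zero. Dimension shifting gives the following principle.
\begin{itemize}
\item[$(*)$] If $0\to T^0\to T^1\to\dots\to T^m$ is an exact sequence of complexes and $T^1,\dots,T^m$ are acyclic, then $H^n(T^0)=0$ for $n<m$.
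\end{itemize}
Indeed, $H^n(T^0)$ is isomorphic to $H^0$ of the image of $T^n\to T^{n+1}$, and this embeds in $H^0(T^{n+1})$.

\begin{lemma}\label{lemma:orbit}
Let $H\subset G$ be a closed subgroup having a closed amenable normal subgroup $N$ with $K^N=0$. Then $D(G/H)$ is acyclic.
\end{lemma}
\begin{proof}
The $G$-space $Y_p=G\times_H(H/N)^{p+1}$ has the factor $G/N$, so it is amenable. Moreover,
\[
L^\infty(Y_p,K)^G=L^\infty((H/N)^{p+1},K)^H=0,
\]
because $N$ acts trivially on $H/N$. Thus $D(Y_p)$ is acyclic.

A Borel section identifies $Y_p$ with $G/H\times(H/N)^{p+1}$. By \eqref{param}, integration over one copy of $H/N$ against a probability measure contracts the sequence
\[
0\to D(G/H)\to D(Y_0)\to D(Y_1)\to\cdots.
\]
Now apply $(*)$.
\end{proof}

Suppose that $G$ maps onto a simple factor $S$ of rank $r$. The spaces $X_I=S/P_I$ consist of the simplices of the Tits building, and $X_\Delta$ consists of the empty simplex. We orient simplices by ordering their types. Put
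\[
T^m=\bigoplus_{|I|+|J|=2r-m}D(X_I\times X_J)\qquad(0\le m\le2r).
\]
The simplicial coboundaries in the two variables give a total differential $T^m\to T^{m+1}$. The next lemma is a measurable Solomon--Tits theorem, as in \cite{M10}. We include the proof to show that it works for $K$.

\begin{lemma}\label{lemma:tits}
The sequence $0\to T^0\to\dots\to T^{2r}$ is exact.
\end{lemma}
\begin{proof}
Let $c$ and $c^-$ be the chambers of $P_\varnothing$ and $P_\varnothing^-$ in the standard apartment. For a proper face $\sigma$ of $c$, possibly empty, let $\Sigma_\sigma$ be the intersection of the half-apartments containing $\sigma$ and $c^-$. There is at least one such half-apartment, so $\Sigma_\sigma$ is contractible. It increases with $\sigma$. By induction we find augmented simplicial chains $\kappa\sigma$ in $\Sigma_\sigma$ with $\partial\kappa\sigma+\kappa\partial\sigma=\sigma$.

The stabilizer of $(\sigma,c^-)$ is generated by the centralizer of the torus and the root groups of those half-apartments. It therefore fixes $\Sigma_\sigma$ pointwise. So $\kappa_{gc^-}(g\sigma)=g\kappa\sigma$ is well defined on the conull orbit in $X_\varnothing\times X_I$, for $I\ne\Delta$. Put
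\[
(hf)(\tau)=\int_{X_\varnothing}f(\kappa_b\tau)\,db,
\]
where $db$ is a quasi-invariant probability measure. Each simplex of $\kappa_b\tau$ depends equivariantly, hence nonsingularly, on $(b,\tau)$. Thus $h$ is a bounded operator on classes of strongly measurable functions, also in the presence of further variables.

If $d$ is the simplicial coboundary, the chain map $\pi=1-dh-hd$ vanishes except in the top degree $r$. Use \eqref{param} and apply these operators in each of the two variables. Let $p$ be the degree in the first variable. Then $h_1+(-1)^p\pi_1h_2$ is a homotopy between $1$ and $\pi_1\pi_2$. The latter map vanishes in total degree less than $2r$.
\end{proof}

\begin{theorem}\label{thm:meas}
Let $G$ be of semisimple type and act continuously on a locally compact space $X$. Then
\[
\Hb^n(G,M(X)^G)\to\Hb^n(G,M(X))
\]
is injective for all $n$ and bijective for $n<2r(G)$.
\end{theorem}
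\begin{proof}
If $l=0$, then $G$ is amenable and both sides vanish for $n\ge1$. Otherwise let $G_i$ be the preimage of $S_i$ in $G$. These normal subgroups generate $G$. Applying $Q_{G_1},\dots,Q_{G_l}$ in turn splits any continuous band equivariantly as
\begin{equation}\label{split}
V=V^G\oplus K_1\oplus\dots\oplus K_l,\qquad K_i^{G_i}=0.
\end{equation}
Suppose that a continuous $E^G$-valued cocycle has a continuous primitive. Choose $V$ containing the values of the primitive and project onto $V^G$. This proves injectivity.

For surjectivity, Lemma \ref{lemma:band}(i) and \eqref{split} reduce us to showing that $H^n(T^0)=0$ for $n<2r$, where $K=K_i$, $S=S_i$ and $r$ is the rank of $S$. By Lemma \ref{lemma:tits} and $(*)$, it is enough to check that every summand of $T^1,\dots,T^{2r}$ is acyclic.

The space in such a summand has a conull $S$-orbit with stabilizer $H=P_I\cap P_J^-$, where $I$ and $J$ are not both $\Delta$. Since $H$ is closed and contains $a_I$ and $a_J$, the two limit retractions preserve it. Their composition is a retraction $H\to L_I\cap L_J$ with solvable kernel. The preimage $N$ of the centre of $L_I\cap L_J$ is a closed solvable normal subgroup of $H$ containing $a_I$ and $a_J$.

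Regard $N$ as a subgroup of $G/R$, and let $\widetilde N$ be its preimage in $G$. It is amenable, and normal in the corresponding stabilizer in $G$. By (d), applied to $K^R$, we have $K^{\widetilde N}=K^{G_i}=0$. Lemma \ref{lemma:orbit} finishes the proof.
\end{proof}

Take $X=G$ and use \eqref{ident} and Lemma \ref{lemma:LM}.

\begin{corollary}\label{cor:hoch}
If $G$ is of semisimple type and $2\le n<2r(G)$, then
\[
\H^n(L^1(G),L^1(G))\cong\H^n(L^1(G),M(G))\cong\Hb^n(G,ZM(G)).
\]
\end{corollary}

In degree two we need more precise information. For $G$ of semisimple type, let $B$ be the product of the spaces of chambers of the $S_i$. It is an amenable $G$-space, and $B^2$ has a conull orbit.

\begin{lemma}\label{lemma:two}
Let $G$ be of semisimple type.
\begin{itemize}
\item[(i)] Suppose that $\xi\in\Hb^2(G,E)$ is represented by a continuous cocycle with values in a continuous band $V$, and also by an alternating cocycle $c$ on $B^3$. Then $\xi=[Pc]$ and $\|\xi\|=\|Pc\|_\infty$.
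\item[(ii)] For $A=L^1(G)$, the map $\delta\colon C^1(A,A)\to C^2(A,A)$ has closed range.
\item[(iii)] If no $S_i$ is of Hermitian type, then $\Hb^2(G,E^G)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lemma:band}(ii), $P$ acts pointwise on all the resolutions in (a). It fixes $\xi$, so $\xi=[Pc]$. By (d), an equivariant strongly measurable function $B^2\to V$ is constant. Hence $Pf=0$ for every alternating equivariant $f\colon B^2\to E$. This gives $\|Pc\|_\infty\le\|c-df\|_\infty$.

(ii) By (i) and Lemma \ref{lemma:band}(i), the seminorm on $\Hb^2(G,M(G))$ is a norm. Apply \eqref{ident} and Lemma \ref{lemma:LM}.

(iii) With trivial coefficients there are no nonzero alternating invariant functions on $B^2$. By (e), every scalar alternating invariant cocycle on $B^3$ is therefore zero. Pair an $E^G$-valued cocycle with a countable dense subset of $C_0(X)$.
\end{proof}

\section{Stability}
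For $m,m'\in C^2(A,A)$ put
\[
(m\circ m')(x,y,z)=m(x,m'(y,z))-m(m'(x,y),z).
\]
Associativity means $m\circ m=0$, and $\delta c=m_0\circ c+c\circ m_0$. The next lemma is a relative version of the iteration in \cite{J77,RT}. It spares us any knowledge of $\Hb^3(G,\CC)$.

\begin{lemma}\label{lemma:newton}
Let $(\cZ^n)_{n\ge1}$ be a closed subcomplex of $(C^n(A,A))_{n\ge1}$ such that $m_0\in\cZ^2$ and $z\circ z\in\cZ^3$ for all $z\in\cZ^2$. Suppose that the quotient complex is exact in degrees $2$ and $3$. Then each associative $m$ close enough to $m_0$ is carried to an element of $\cZ^2$ by an invertible operator $T$ with $\|T-1\|=O(\|m-m_0\|)$.
\end{lemma}
\begin{proof}
By the open mapping theorem there is a constant $C_0$ such that each $c\in C^2(A,A)$ admits $b\in C^1(A,A)$ with
\begin{equation}\label{open}
\|b\|\le C_0\|c\|,\qquad\dist(c-\delta b,\cZ^2)\le C_0\dist(\delta c,\cZ^3).
\end{equation}
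Put $\eps=\|m-m_0\|$ and $\eta=\dist(m,\cZ^2)\le\eps$. Write $m=z+c$ with $z\in\cZ^2$ and $\|c\|\le2\eta$. Then
\[
0=m\circ m=z\circ z+\delta c+O(\eps\eta),
\]
so $\dist(\delta c,\cZ^3)=O(\eps\eta)$.

Choose $b$ as in \eqref{open}. The operator $T=1+b$ carries $m$ to
\[
m'=Tm(T^{-1}\cdot\,,T^{-1}\cdot\,)=m-\delta b+O(\eps\eta).
\]
So, for a constant $C$, the corresponding quantities for $m'$ satisfy
\[
\eta'\le C\eps\eta,\qquad\eps'\le\eps+C\eta,\qquad\text{and}\quad\|b\|\le C\eta.
\]
If $\eps$ is small enough, iteration gives $\eta_j\le2^{-j}\eps$ and $\eps_j\le(1+2C)\eps$. The products $(1+b_j)\cdots(1+b_0)$ converge to the required operator.
\end{proof}

Let $G$ be of semisimple type and put $\bar G=G/R$. We claim that every central measure is supported on $R$. Indeed, let $\nu$ be a finite positive conjugation-invariant measure on $S_i$, and let $a=a_\varnothing$. In a suitable faithful matrix representation, conjugation by $a$ multiplies each entry by a power of $t$. By Poincar\'e recurrence, the support of $\nu$ commutes with $a$. Being invariant, it commutes with all conjugates of $a$, so it is contained in $\{e\}$.

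Disintegrate $f\in L^1(G)$ as $\int_{\bar G}f^x\,dx$, where $f^x$ is an absolutely continuous measure on the coset $x$. For $n\ge1$ and $u\in\Lw(\bar G^n,ZM(G))$, put
\[
m_u(f_1,\dots,f_n)=\int_{\bar G^n}u(x_1,\dots,x_n)*f_1^{x_1}*\dots*f_n^{x_n}\,dx.
\]
The integrand is absolutely continuous on the coset $x_1\cdots x_n$, so $m_u$ has values in $L^1(G)$. Its kernel in \eqref{kernel} is the inflation of $u$. For $n=2$ we have $m_u\circ m_u=m_w$, where
\begin{equation}\label{assoc}
w(x,y,z)=u(x,yz)*u(y,z)-u(xy,z)*u(x,y).
\end{equation}
When $w=0$ we call $m_u$ a {\em twisted convolution}.

\begin{theorem}\label{thm:stab}
Let $G$ be of semisimple type with $r(G)\ge2$. Then every associative product $m$ on $L^1(G)$ close enough to $m_0$ is isomorphic to a twisted convolution, by an operator $T$ with $\|T-1\|=O(\|m-m_0\|)$. If no $S_i$ is of Hermitian type, the same holds with $m_0$ in place of the twisted convolution. In particular, $L^1(G)$ is then stable.
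\end{theorem}
\begin{proof}
Let $\cZ^n$ consist of the cochains $m_u$. This is a closed subcomplex. By (c), its cohomology in degrees $n\ge2$ is $\Hb^n(G,ZM(G))$. By Theorem \ref{thm:meas} and Lemma \ref{lemma:LM}, this maps injectively to $\H^n(L^1(G),L^1(G))$ for $n=2,3,4$, and surjectively for $n=2,3$. So the quotient complex is exact in degrees $2$ and $3$. Lemma \ref{lemma:newton} and \eqref{assoc} give the first assertion.

The resulting $u$ satisfies $\|u-\delta_e\|_\infty=O(\|m-m_0\|)$. Thus $\log u$ is defined in the commutative Banach algebra $ZM(G)$, and it is an additive cocycle by \eqref{assoc}. Suppose that there is no Hermitian factor. By Lemma \ref{lemma:two}(iii) and the open mapping theorem,
\[
\log u(x,y)=\beta(x)+\beta(y)-\beta(xy),\qquad\|\beta\|_\infty=O(\|m-m_0\|).
\]
The operator $f\mapsto\int e^{\beta(x)}*f^x\,dx$ carries $m_u$ to $m_0$.
\end{proof}

\section{Deformations}
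By a {\em deformation} of $A$ we mean a family of associative products $m_\eps=\sum_{n\ge0}\eps^nm_n$ that converges in norm for small $\eps$. It is {\em essential} if the cocycle $m_1$ is not a coboundary.

\begin{lemma}\label{lemma:ess}
If $\delta\colon C^1(A,A)\to C^2(A,A)$ has closed range and $A$ has an essential deformation, then $A$ is not stable.
\end{lemma}
\begin{proof}
Suppose that $A$ is stable. Let $\beta=\beta(\eps)$ be the infimum of $\|T-1\|$ over the isomorphisms $T\colon(A,m_\eps)\to(A,m_0)$, so that $\beta\to0$ as $\eps\to0$. Choose such a $T=1+b$ with $\|b\|\le\beta+|\eps|$. Then
\begin{equation}\label{first}
\delta b=\eps m_1+O\bigl((\beta+|\eps|)^2\bigr).
\end{equation}
Since the range is closed, there is a bounded derivation $D$ with $\|b-D\|=O(|\eps|+\beta^2)$. The operator $e^{-D}T$ is another isomorphism, and $\|e^{-D}T-1\|=O(|\eps|+\beta^2)$. Hence $\beta=O(|\eps|)$. Now \eqref{first} shows that $m_1$ lies in the closure of the range of $\delta$, a contradiction.
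\end{proof}

The first-order term of the next construction is the integral of an exact form over geodesic triangles. Classes of this kind go back to Barge and Ghys \cite{BG}; see \cite{MS} for related vector-valued classes. The point is that ours can be integrated to an associative product.

\begin{lemma}\label{lemma:rankone}
Let $G$ be a connected semisimple Lie group with finite centre, having a simple normal subgroup $G_1$ of real rank one. Then $L^1(G)$ has an essential deformation.
\end{lemma}
\begin{proof}
The group $G$ acts on the symmetric space $\XX$ of $G_1$. Fix $o\in\XX$. Choose $R_0>0$ and an even smooth function $f$ on $\RR$ that is positive on $(-R_0,R_0)$ and zero elsewhere. For $y\in G_1$ define a $1$-form on $\XX$ by
\[
\alpha^y_p(v)=f(d(p,yp))\,\langle v,\exp_p^{-1}(yp)\rangle.
\]
Letting $y$ vary, we get a smooth $1$-form $\alpha$ with values in $C_c(G_1)\subset L^1(G_1)\subset M(G)$. It is equivariant for conjugation by $G$.

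{\em Step 1: a formal product.} We work with formal power series in $\eps$ whose coefficients are compactly supported measures on $G$, and write convolution as juxtaposition. For the geodesic $\gamma\colon[0,1]\to\XX$ from $p$ to $p'$, put
\[
h(p,p')=\sum_{n\ge0}\eps^n\int_{0<t_1<\dots<t_n<1}\alpha(\dot\gamma(t_1))\cdots\alpha(\dot\gamma(t_n))\,dt.
\]
Set $\varphi(g)=h(o,go)\delta_g$. Equivariance gives
\begin{equation}\label{equiv}
\delta_{x^{-1}}h(xo,x'o)\delta_{x'}=\varphi(x^{-1}x').
\end{equation}
The map $\Phi\mu=\int\varphi(g)\,d\mu(g)$ is the identity modulo $\eps$, so it is invertible. Therefore
\[
\mu\star\nu=\Phi^{-1}(\Phi\mu\,\Phi\nu)=\sum_n\eps^nm_n(\mu,\nu)
\]
is an associative product.

The coefficients of $\Phi$, $\Phi^{-1}$ and $\star$ are obtained by integrating weak$^*$ continuous kernels, locally bounded in norm and support. They therefore commute with the integrals below. For $n\ge1$, the measure $m_n(\delta_g,\delta_{g'})$ is absolutely continuous on the coset $G_1gg'$. Hence $m_n$ takes absolutely continuous measures on $G$ to absolutely continuous measures.

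{\em Step 2: two identities.} Let $w(s)$ be the geodesic from $go$ to $gg'o$, and let $t\mapsto\sigma(s,t)$ be the geodesic from $o$ to $w(s)$, where $0\le s,t\le1$. Define the curvature by
\[
\Omega(v,v')=\eps\,d\alpha(v,v')+\eps^2[\alpha(v),\alpha(v')].
\]
Differentiating the ordered exponential and integrating by parts in $t$ gives the usual formula for the variation of holonomy:
\[
\frac d{ds}\bigl(h(o,w)h(w,gg'o)\bigr)
=\int_0^1h(o,\sigma)\,\Omega(\partial_s\sigma,\partial_t\sigma)\,h(\sigma,w)\,h(w,gg'o)\,dt.
\]
Choose $x=x(s,t)$ and $z=z(s)$ continuously in $G_1$, with $xo=\sigma$ and $zo=w$. Integrating over $s$ and using \eqref{equiv}, we get
\begin{equation}\label{stokes}
\varphi(g)\varphi(g')=\varphi(gg')-\iint\varphi(x)\,\Omega_{s,t}\,\varphi(x^{-1}z)\,\varphi(z^{-1}gg')\,ds\,dt,
\end{equation}
where $\Omega_{s,t}=\Omega_o(x^{-1}\partial_s\sigma,x^{-1}\partial_t\sigma)$.

The two coefficients of $\Omega_{s,t}$ are supported in
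\[
\Lambda=\{g\in G:d(o,go)\le2R_0\},
\]
and their norms are $O(|\partial_s\sigma\wedge\partial_t\sigma|)$. The sectional curvature of $\XX$ is bounded above by a negative constant. Hence the area of the geodesic cone $\sigma$ is bounded independently of $g$ and $g'$ \cite{IY}. This is where convergence will use the rank one assumption.

Next let $g\in\Lambda$, and let $\gamma(t)=x_to$ be the geodesic from $o$ to $go$. The differential equation for $h$ gives
\begin{equation}\label{duhamel}
\delta_g=\varphi(g)-\eps\int_0^1\varphi(x_t)\,\alpha_o(x_t^{-1}\dot\gamma(t))\,\delta_{x_t^{-1}g}\,dt.
\end{equation}
The last two factors are supported in $\Lambda$ and are uniformly bounded in norm.

{\em Step 3: convergence.} Let $M(\eps)$ be the series whose $n$th coefficient is the supremum of $\|m_n(\delta_g,\delta_{g'})\|$ over $g,g'\in G$. Define $N(\eps)$ in the same way from the coefficients of $\Phi^{-1}\delta_g$, $g\in\Lambda$. For the moment the coefficients may be infinite. Apply $\Phi^{-1}$ to \eqref{stokes} and \eqref{duhamel}. This replaces each $\varphi(x)$ by $\delta_x$ and convolution by $\star$. We obtain the coefficientwise inequalities
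\[
M\le1+C(\eps+\eps^2)M^3N,\qquad N\le1+C\eps M^2N^2.
\]
By induction on the degree, $M$ and $N$ are dominated by the power series solution of $L=1+C(\eps+\eps^2)L^4$. This series converges near $0$, by the implicit function theorem. So the $m_n$ extend to $L^1(G)$ with at most exponentially growing norms. By density they define a deformation.

{\em Step 4: the first-order term.} Let $\theta(p,p')$ be the integral of $\alpha$ along the geodesic from $p$ to $p'$, and put
\[
c(p_0,p_1,p_2)=\theta(p_0,p_1)+\theta(p_1,p_2)+\theta(p_2,p_0).
\]
Then $m_1(\delta_g,\delta_{g'})=c(o,go,gg'o)\delta_{gg'}$. So, under \eqref{ident}, $m_1$ corresponds to the bounded continuous cocycle $c(g_0o,g_1o,g_2o)$. It suffices to show that the restriction $\xi\in\Hb^2(G_1,M(G))$ of its class is nonzero for a suitable $R_0$.

Let $B=\partial\XX$. The support of $\alpha^y$ accumulates in $B$ only at fixed points of $y$, and this holds locally uniformly in $y$. Consequently $\theta(p,p')(y)$ extends continuously to distinct $p,p'\in\XX\cup B$, as long as $y$ fixes no ideal endpoint. For given endpoints, the excluded $y$ form a null set. By Fatou's lemma, $c$ thus extends to a bounded measurable alternating equivariant cocycle with values in the continuous band $V=L^1(G_1)$.

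Regard this extension as a cocycle on the amenable $G_1$-space $G_1\sqcup B$. By (a), its restrictions to $G_1^3$ and $B^3$ represent the same class $\xi$. By Lemma \ref{lemma:two}(i) and continuity, we need only find distinct $p_0,p_1,p_2\in B$, and $y$ fixing none of them, with $c(p_0,p_1,p_2)(y)\ne0$.

Let $y$ be a nontrivial transvection along a geodesic $\ell$, and let $\Pi$ be a totally geodesic hyperbolic plane containing $\ell$. On $\Pi$, the displacement $d(p,yp)$ is a strictly increasing function of $d(p,\ell)$. Take a geodesic $p_0p_1$ in $\Pi$ at distance $1$ from $\ell$. Take $p_2$ in the open boundary arc that this geodesic separates from $\ell$. The other two sides of the ideal triangle are at distance greater than $1$ from $\ell$.

Let $R_0$ be the displacement at distance $1+\tau$ from $\ell$, with $\tau>0$ small. Then $\alpha^y$ vanishes on the other two sides. On $p_0p_1$ it is supported in a short arc about the point $p$ nearest to $\ell$. The perpendicular from $p$ to $\ell$ is orthogonal to $p_0p_1$, and its full geodesic does not contain $yp$. So $\exp_p^{-1}(yp)$ has a nonzero component along $p_0p_1$. For small $\tau$ the integrand therefore has constant nonzero sign inside the arc. Hence $c(p_0,p_1,p_2)(y)\ne0$.
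\end{proof}

\begin{theorem}\label{thm:main}
For a connected semisimple Lie group $G$ with finite centre, the following are equivalent:
\begin{itemize}
\item[(i)] $L^1(G)$ is stable;
\item[(ii)] $\H^2(L^1(G),L^1(G))=0$;
\item[(iii)] no noncompact simple factor of $G$ has real rank one or is of Hermitian type.
\end{itemize}
\end{theorem}
\begin{proof}
(iii)$\Rightarrow$(i). This is a case of Theorem \ref{thm:stab}.

(iii)$\Rightarrow$(ii). Apply Corollary \ref{cor:hoch} and Lemma \ref{lemma:two}(iii).

(i)$\Rightarrow$(iii) and (ii)$\Rightarrow$(iii). Suppose that (iii) fails. We claim that $L^1(G)$ has an essential deformation. For a rank one factor this is Lemma \ref{lemma:rankone}. For a Hermitian factor, (c) and (e) give a scalar cocycle $\omega\in L^\infty(\bar G^2)$ whose class in $\Hb^2(G,\CC)$ is nonzero. The twisted convolutions with $u=e^{\eps\omega}\delta_e$ form a deformation. It is essential because total mass gives an equivariant projection $M(G)\to\CC\delta_e$.

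The first-order term of an essential deformation contradicts (ii). By Lemmas \ref{lemma:two}(ii) and \ref{lemma:ess}, the deformation also contradicts (i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADR}
Anantharaman-Delaroche, C. and Renault, J.
{\em Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.
\bibitem{BBBS}
Bader, Sa., Bader, Sh., Bader, U. and Sauer, R.
{\em Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.
\bibitem{BGM}
Bader, U., Gelander, T. and Monod, N.
{\em A fixed point theorem for $L^1$ spaces}, Invent. Math. \textbf{189} (2012), 143--148.
\bibitem{BG}
Barge, J. and Ghys, \'E.
{\em Surfaces et cohomologie born\'ee}, Invent. Math. \textbf{92} (1988), 509--526.
\bibitem{BM1}
Burger, M. and Monod, N.
{\em Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1} (1999), 199--235.
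\bibitem{BM2}
Burger, M. and Monod, N.
{\em Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002), 219--280.
\bibitem{Choi}
Choi, Y.
{\em Simplicial cohomology of augmentation ideals in $\ell^1(G)$}, arXiv:0711.3669.
\bibitem{IY}
Inoue, H. and Yano, K.
{\em The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982), 83--89.
\bibitem{J72}
Johnson, B. E.
{\em Cohomology in Banach algebras}, Mem. Amer. Math. Soc. \textbf{127} (1972).
\bibitem{J77}
Johnson, B. E.
{\em Perturbations of Banach algebras}, Proc. London Math. Soc. (3) \textbf{34} (1977), 439--458.
\bibitem{J91}
Johnson, B. E.
{\em Weak amenability of group algebras}, Bull. London Math. Soc. \textbf{23} (1991), 281--284.
\bibitem{Los}
Losert, V.
{\em The derivation problem for group algebras}, Ann. of Math. \textbf{168} (2008), 221--246.
\bibitem{Mar}
Margulis, G. A.
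{\em Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{M01}
Monod, N.
{\em Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.
\bibitem{M10}
Monod, N.
{\em On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. \textbf{640} (2010), 167--202.
\bibitem{MS}
Monod, N. and Shalom, Y.
{\em Cocycle superrigidity and bounded cohomology for negatively curved spaces}, J. Differential Geom. \textbf{67} (2004), 395--455.
\bibitem{Neuf}
Neufang, M.
{\em Abstrakte Harmonische Analyse und Modulhomomorphismen \"uber von Neumann-Algebren}, Dissertation, Saarbr\"ucken, 2000.
\bibitem{Pirk}
Pirkovskii, A. Yu.
{\em Biprojectivity and biflatness for convolution algebras of nuclear operators}, arXiv:math/0206233.
\bibitem{RT}
Raeburn, I. and Taylor, J. L.
{\em Hochschild cohomology and perturbations of Banach algebras}, J. Funct. Anal. \textbf{25} (1977), 258--266.
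\bibitem{Zim}
Zimmer, R. J.
{\em Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
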